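\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\tr}{tr}

\title{Quantum character varieties are varieties of characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Characters do not generate the coordinate rings of $G$-character varieties in general, for example for $G=SO(2n,\C)$. We prove that quantization removes this defect for every semisimple $G$ and every $q$ outside a finite set of roots of unity: the $G$-skein module of every connected oriented $3$-manifold is spanned by links, and by knots if the center of $G$ is cyclic.

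In fact, the links in a single homotopy class span everything that homology and the symmetries of the Dynkin diagram allow. As an application, every homology sphere contains a knot whose colorings span its generic skein module.
\end{abstract}

\maketitle

Let $G$ be a connected semisimple complex algebraic group and $\Gamma$ a finitely generated group. The most natural functions on the character variety $X_G(\Gamma)=\Hom(\Gamma,G)/\!/G$ are the generalized trace functions
$$\tau_{\phi,\gamma}([\rho])=\tr\phi\rho(\gamma),$$
where $\gamma\in\Gamma$ and $\phi$ is a representation of $G$. Sikora proved that they do not generate $\C[X_G(\Gamma)]$ for $G=SO(2n,\C)$, $n\geq2$, and $\Gamma$ free of rank two, \cite{S-SO}. Such a failure is the rule. By the work of Larsen and Yu, \cite{La,Yu}, for every simple $G$ other than $SL(n,\C)$, $Sp(2n,\C)$, $SO(2n+1,\C)$ and $G_2$, these functions do not even separate the points of $X_G(\Gamma)$ for some $\Gamma$. We show that the opposite holds after quantization.

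If $\Gamma$ is the fundamental group of a connected oriented $3$-manifold $M$, then the quantization of $\C[X_G(\Gamma)]$ is the skein module $\Sk(M)=\Sk_G(M)$, cf. \cite{Bu,PS,GJS}. It depends on a field $\K$, which we take of characteristic zero, and on $q\in\K^*$. It is spanned by ribbon graphs in $M$ whose edges are colored by tilting modules over the quantum group $U$ of $G$ and whose vertices (coupons) are colored by intertwiners. The relations are those of the Reshetikhin--Turaev evaluation in balls, \cite{Tu}. (If $q=1$ or $q$ is not a root of unity, then all modules are tilting.)

For $q=1$ and a handlebody $M$, the skein module is $\C[X_G(\pi_1M)]$ by the Peter--Weyl theorem. A knot in the class $\gamma$, colored by $\phi$, is the function $\tau_{\phi,\gamma}$, and a link is a product of such functions. Hence the theorem of \cite{S-SO} says that links do not span the $SO(2n,\C)$-skein module of the genus two handlebody at $q=1$.

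There are two evident restrictions on what a family of links can span. Let $\Lambda$ be the character lattice of a maximal torus of $G$, let $Q$ be the root lattice, and let $A=\Lambda/Q$. Every module is a direct sum of modules whose weights lie in a single class in $A$. A graph colored by such modules is a $1$-cycle with coefficients in $A$, whose homology class is its degree. Therefore,
$$\Sk(M)=\bigoplus_{\xi\in H_1(M;A)}\Sk(M)_\xi .$$
The second restriction is symmetry. Fix distinct nonzero dominant weights $\lambda_1,\dots,\lambda_d$, such that each simple factor of $G$ acts nontrivially in at least one of the corresponding irreducible representations $\phi_1,\dots,\phi_d$. Let $V_1,\dots,V_d$ be the Weyl modules over $U$ with these highest weights. Denote by $\Omega$ the group of Dynkin diagram automorphisms fixing every $\lambda_i$. We assume that $\Omega$ preserves $\Lambda$, which is automatic if $\Omega$ is trivial or $\bigoplus\phi_i$ is faithful. Then $\Omega$ acts on $\Sk(M)$, and it fixes all links colored by the $V_i$.

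Our main result says that there are no other restrictions. All links are framed and oriented. Two colored links are homotopic if their components can be paired so that paired components have the same color and are freely homotopic.

\begin{theorem}\label{main}
There is a number $N$, independent of $\K$ and $M$, with the following property. Suppose that $q$ is not a root of unity of order at most $N$. Then for every connected oriented $3$-manifold $M$ and every link $L\subset M$ whose set of colors is $\{V_1,\dots,V_d\}$, the links homotopic to $L$ span $\Sk(M)_{\deg L}^\Omega$.
\end{theorem}

We say that a statement holds \emph{for almost all $q$} if there is $N$ such that it holds for all $\K$ and all $q$ other than the roots of unity of order at most $N$. For $q=1$ the links homotopic to $L$ all represent one and the same function.

\begin{corollary}\label{links}
(1) If $A$ is generated by $d\geq 1$ elements then, for almost all $q$, the skein modules of all connected oriented $3$-manifolds are spanned by $d$-component links. The assumption on $A$ is necessary. In particular, knots suffice if and only if the center of $G$ is cyclic.\\
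(2) If $G$ is simple and simply connected then, at all sufficiently large levels, the Witten--Reshetikhin--Turaev space of every closed connected surface is spanned by the vectors of such links in a handlebody.
\end{corollary}

For example, for $SO(2n,\C)$ one can apply Theorem \ref{main} to the defining representation together with $D_n^+$, whose highest weight is twice that of a half-spin representation. These are the two representations whose characters distinguish generic points in \cite{S-SO}. For the simply connected groups $G_2,F_4,E_6,E_7,E_8$, the skein modules are spanned by knots colored by the representation of dimension $7,26,27,56,248$, respectively. For any faithful irreducible representation, the knots of that color span $\Sk(M)^\Omega$. This answers the quantum version of a question of Lawton and Sikora, \cite{LS}.

Theorem \ref{main} follows from a first fundamental theorem of invariant theory. A string link is a framed tangle without closed components whose $j$-th strand joins the $j$-th bottom point to the $j$-th top point.

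\begin{theorem}\label{local}
For almost all $q$ the following holds. For every $n$ and every $Y=V_{i_1}\ot\dots\ot V_{i_n}$ involving each of $V_1,\dots,V_d$, the operators of string links span $\End_U(Y)^\Omega$.
\end{theorem}

It is essential that the excluded set does not depend on $n$. For a fixed root of unity, the modules $Y$ are in general not semisimple.

For generic $q$, theorems of this type are classical for the defining representations of the groups of types $A$--$D$, beginning with Jimbo's Schur--Weyl duality, \cite{Ji}. Lehrer and Zhang proved that braids suffice for strongly multiplicity free modules, including the $7$-dimensional module of $G_2$, \cite{LZ}. On the skein side, vertices can be removed by explicit relations for $SL(n,\C)$, \cite{S-SU}, and for $G_2$, \cite{Ku}. Our proof uses no such relations. It uses two known ideas: the asymptotics of the fusion operators of Etingof and Varchenko, \cite{EV}, and the light ladders of Elias, \cite{El}, cf. also \cite{AST}. It does not give an explicit $N$, and we do not determine the exceptional roots of unity.

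If the color is allowed to vary, then even the knot can be fixed.

\begin{theorem}\label{oneknot}
Suppose that $q$ is not a root of unity. Let $\gamma\in\pi_1M$, and assume that $G$ is adjoint or that $\gamma$ generates $H_1(M;\Z)$. Then for every finite dimensional quotient $E$ of $\Sk(M)$ there is a knot in the class $\gamma$ whose colorings by simple modules span $E$.
\end{theorem}

By \cite{GJS}, $\Sk(M)$ itself is finite dimensional for closed $M$ and $\K=\Q(q)$. Hence, if in addition $H_1(M;\Z)$ is cyclic or $G$ is adjoint, then $M$ contains a solid torus whose skein module maps onto $\Sk(M)$.

Finally, Theorem \ref{local} shows what has to be added to characters at $q=1$. Let $\{e_a\}$ be an orthonormal basis of the Lie algebra of $G$ for the Killing form. Consider the functions
\begin{equation}\label{e_chord}
[\rho]\mapsto\sum_a\ \prod_{i=1}^d\tr\phi_i\big(\rho(\gamma_{i,0})\,e_{a(i,1)}\,\rho(\gamma_{i,1})\cdots e_{a(i,k_i)}\,\rho(\gamma_{i,k_i})\big).
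\end{equation}
Here $\gamma_{i,j}\in\Gamma$, the places $(i,j)$ with $1\leq j\leq k_i$ are divided into pairs, and $a$ runs over the labelings which are constant on each pair.

\begin{proposition}\label{classical}
If $\bigoplus\phi_i$ is faithful then the functions (\ref{e_chord}) span $\C[X_G(\Gamma)]^\Omega$, for every finitely generated $\Gamma$.
\end{proposition}

These are the chord diagram functions of Andersen, Mattes and Reshetikhin. With any number of loops, they were shown to span for several classical groups in \cite{AMR} and for $G_2$ in \cite{Ma}. A related theorem on invariants of simple algebras is due to Iltyakov, \cite{Il}.

\section{Proof of Theorem \ref{main}}

Denote the roots by $\Phi$, the simple roots by $\alpha_1,\dots,\alpha_r$, the Weyl group by $W$, the dominant weights in $\Lambda$ by $\Lambda^+$, and half the sum of the positive roots by $\delta$. Fix, once and for all, a positive multiple $(\,,)$ of the Killing form which is integral on $\Lambda$ and for which all $(\alpha_i,\alpha_i)$ are even. Let $U$ be Lusztig's quantum group with divided powers, with the coproduct
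$$E_i\mapsto E_i\ot1+K_i\ot E_i,\qquad F_i\mapsto F_i\ot K_i^{-1}+1\ot F_i.$$
All modules are finite dimensional and graded, $Y=\bigoplus_{\mu\in\Lambda}Y[\mu]$, with $K_i$ acting on $Y[\mu]$ by $q^{(\mu,\alpha_i)}$. They carry the standard ribbon structure. A vector is singular if it is killed by all $E_i^{(n)}$, $n\geq 1$.

Let $V(\mu)$ and $\nabla(\mu)$ be the Weyl and the dual Weyl module of highest weight $\mu$. A module is tilting if it has both a $V$-filtration and a $\nabla$-filtration. We use the following standard facts, cf. \cite[Ch. 14, 27, 31]{Lu}, \cite{An,Pa,Sa}.
\begin{enumerate}
\item[(T1)] $\Hom_U(V(\mu),Y)$ is the space of singular vectors in $Y[\mu]$. As a $U^+$-module, $\nabla(\mu)^*$ is generated by its lowest vector $v$, with the defining relations $E_i^{(n)}v=0$ for $n>\langle\mu,\alpha_i^\vee\rangle$.
\item[(T2)] $\mathrm{Ext}^1(Y,Z)=0$ if $Y$ has a $V$-filtration and $Z$ has a $\nabla$-filtration. Each of these two classes is closed under tensor products.
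\item[(T3)] Indecomposable tilting modules are classified by their highest weights.
\end{enumerate}
If $q$ is not a root of unity, then all modules are semisimple and the $V(\mu)$ are simple, with nonzero quantum dimensions and with the classical characters $\chi_\mu$, \cite{Ja}.

A \emph{word} is a tensor product of modules $V_i$ and $V_i^*$. It is \emph{balanced} if each $V_i$ occurs in it as many times as $V_i^*$. A \emph{matching} of a balanced word is a bijection between the letters $V_i$ and the letters $V_i^*$, for each $i$. The group $\Omega$ acts on $U$ by permuting the generators, preserving the ribbon structure. It acts compatibly on each $V_i$, fixing the highest weight vector. Hence it acts on morphisms between words. This action respects compositions and tensor products, and it fixes the operators of tangles colored by the $V_i$. By bending and braiding the ends, Theorem \ref{local} is equivalent to the following statement.
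\begin{equation}\label{e_match}
\parbox{0.85\textwidth}{\it For every balanced word $Y$ involving all colors and every matching of it, $\Hom_U(\one,Y)^\Omega$ is spanned by tangles without closed components which realize that matching.}
\end{equation}

We will use specialization in the following form. Weyl modules, their duals, the action of $\Omega$ and the operators of tangles are all given by matrices over $\Z[q^{\pm1}]$. The rank of such a matrix drops only at the roots of a nonzero polynomial. Also, an identity over $\Q(q)$ can be specialized away from its poles. Therefore, each of the following assertions holds for almost all $q$, provided that it holds whenever $q$ is not a root of unity:
\begin{itemize}
\item a given Weyl module is simple (hence tilting) of nonzero quantum dimension;
\item a given Weyl module is a direct summand of a given word;
\item the operator of a given tangle, or the whole of $\Hom_U(\one,Y)^\Omega$ for a given word $Y$, lies in the span of a given set of tangles.
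\end{itemize}
We will impose only finitely many such conditions.

We now derive Theorem \ref{main} from Theorem \ref{local}, which is proved in the next section.

Assume that the $V_i$, and one Weyl module from each class in $A$, are simple of nonzero quantum dimension. The representation $\bigoplus\phi_i\ot\phi_i^*$ of the adjoint group is faithful and self-dual, so its tensor powers contain all irreducible representations of that group. Hence we can also assume that, for $\eta$ in a finite generating set of the monoid $Q\cap\Lambda^+$, the module $V(\eta)$ is simple and is a summand of a tensor product of modules $V_i\ot V_i^*$. By (T3), every tilting module with weights in $Q$ is then a summand of a direct sum of such products.

The links homotopic to $L$ lie in $\Sk(M)^\Omega_{\deg L}$. For the converse, consider any ribbon graph $S$ of degree $\deg L$. Triangulate the interior of $M$ and isotope $S$ into a thin neighborhood of the $1$-skeleton. After evaluation near the vertices, $S$ consists of one coupon at each of finitely many vertices and one band along each of finitely many edges. The classes of the colors of these bands form a simplicial cycle $z$ with coefficients in $A$. A homotopy of $L$ into the $1$-skeleton gives another such cycle, $z_L$, and
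$$z_L-z=\partial\sum_\Delta c_\Delta\Delta,$$
where $\Delta$ runs over finitely many triangles and $c_\Delta\in A$. For each $\Delta$, add to $S$ a circle running inside $\Delta$ near its boundary, colored by a tilting module of class $c_\Delta$ and of nonzero quantum dimension. This circle bounds a disk disjoint from the rest of the graph, so it only multiplies $S$ by a nonzero scalar. Therefore, we can assume that $z=z_L$.

Let $H$ be a regular neighborhood of a finite connected subgraph of the $1$-skeleton, which contains all edges used so far and is not a tree. It is a ball $B$ with $1$-handles attached. We can assume that $S$ has a single coupon, in $B$, and a single band in each handle $h$, colored by a module $Y_h$. By a homotopy, we make $L\subset H$ run through the handles in parallel strands, with every component entering some handle. The strands of $L$ in $h$ form a word $Z_h$, of the same class in $A$ as $Y_h$.

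Since $Z_h$ has nonzero quantum dimension, $Y_h$ is a summand of $Z_h\ot(Z_h^*\ot Y_h)$. The weights of $Z_h^*\ot Y_h$ lie in $Q$. Hence the identity of $Y_h$ is a sum of maps, each of which factors through a word
$$Z_h\ot(V_{i_1}\ot V_{i_1}^*)\ot\dots\ot(V_{i_k}\ot V_{i_k}^*).$$
Slide the two factors of each map into $B$. That expresses $S$ as a sum of graphs with a single coupon, whose strands outside $B$ are those of $L$ together with some antiparallel pairs.

Each of these graphs has a matching of its legs which produces a link homotopic to $L$. Namely, join the strands of $L$ as in $L$. Then join the two strands of each extra pair at one end, and splice the resulting null-homotopic path into a component of $L$ of the same color. Since $B$ is simply connected, every tangle in $B$ without closed components which realizes this matching yields a link homotopic to $L$.

Finally, let $x\in\Sk(M)^\Omega_{\deg L}$ and write it as a sum of such graphs. Averaging over $\Omega$ preserves $x$ and changes only the coupons, making them $\Omega$-invariant. Now the statement follows from (\ref{e_match}). \qed

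\medskip
\noindent{\it Proof of Corollary \ref{links}:} (1) Choose $\lambda_1,\dots,\lambda_d$ whose classes $a_1,\dots,a_d$ generate $A$, with $\lambda_1$ regular and fixed by no nontrivial diagram automorphism. Then $\Omega$ is trivial. Every element of $H_1(M;A)=H_1(M;\Z)\ot A$ has the form $\sum[\gamma_i]\ot a_i$, so it is the degree of a $d$-component link, and Theorem \ref{main} applies.

Conversely, color the cores of the handles of a genus $g$ handlebody by modules of nonzero quantum dimension whose classes generate $A$. This link is nonzero, as one sees by embedding the handlebody in $S^3$. Its degree is a surjection $\Z^g\to A$. If that degree is a sum of $d$ elementary tensors, then $A$ is generated by $d$ elements.

(2) The modular category in question is a quotient of the category of tilting modules by a full ribbon functor, \cite{An,Sa}. The state space is spanned by the ribbon graphs in a handlebody, \cite{Tu}. Hence it is a quotient of the skein module of that handlebody. The order of $q$ tends to infinity with the level. \qed

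\section{Proof of Theorem \ref{local}}

Replacing $G$ by its image under $\bigoplus\phi_i$ does not affect the statement. Therefore, in this section and in the next one we assume that $\Lambda=Q+\sum\Z\lambda_i$. Since $G$ is semisimple, each of its irreducible representations then occurs in a tensor product of the $\phi_i$.

The theorem follows from three propositions.

\begin{proposition}\label{reconnect}
Suppose that $q$ is not a root of unity and $V$ is simple. Then the identity of $V\ot V$ is a linear combination of tangles without closed components, whose two strands join each bottom point to the other top point.
\end{proposition}

Any two strands of the same color can be brought side by side with parallel orientations. Proposition \ref{reconnect} then allows us to \emph{reconnect} them. If they belong to different components, one of which is closed, then these components merge. If they belong to different arcs, then these arcs exchange their terminal points. No new components are created.

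\begin{proposition}\label{generic}
Suppose that $q$ is not a root of unity. For every balanced word $Y$, the space $\Hom_U(\one,Y)^\Omega$ is spanned by tangles, possibly with closed components, colored by $V_1,\dots,V_d$.
\end{proposition}

Let $\omega_1,\dots,\omega_s$ be nonzero generators of the monoid $\Lambda^+$, including the highest weights of all $\phi_i$ and $\phi_i^*$. For a sequence $x=(j_1,\dots,j_n)$ put $T_x=V(\omega_{j_1})\ot\dots\ot V(\omega_{j_n})$. Let $\mathcal S_m$ be the linear monoidal category, with objects $T_x$, generated by all morphisms $T_x\to T_y$ with $x$ and $y$ of length at most $m$.

\begin{proposition}\label{bounded}
There is $m$ such that, for all $\K$ and $q$ for which the $V(\omega_j)$ are simple, every morphism $\one\to T_x$ belongs to $\mathcal S_m$.
\end{proposition}

\noindent{\it Proof of Theorem \ref{local}:} For almost all $q$, each $V(\omega_j)$ is simple and is a summand of a fixed word $Y_j$. Let $Y$ be any balanced word. Each of its letters is isomorphic to some $V(\omega_j)$, and we treat these isomorphisms as coupons. By Proposition \ref{bounded}, $\Hom_U(\one,Y)$ is spanned by graphs whose coupons have at most $2m$ legs and whose inner edges are colored by the $V(\omega_j)$. Replace each inner edge by the strands of $Y_j$, absorbing the inclusion and the projection into the adjacent coupons. Thus $\Hom_U(\one,Y)$ is spanned by graphs with edges colored by the $V_i$ and with coupons having at most $m'$ legs, where $m'$ is independent of $Y$ and $q$.

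Fix the shape of such a graph, and let $H_1,\dots,H_n$ be the spaces of possible labels of its coupons. The evaluation
$$H_1\ot\dots\ot H_n\to\Hom_U(\one,Y)$$
is $\Omega$-equivariant. Hence $\Hom_U(\one,Y)^\Omega$ is spanned by the images of the spaces $(\bigotimes H_c)^\Omega$, for all shapes. Let the torus $\mathbb G_m^d$ act on $H_c$ by the character which counts the outgoing minus the incoming legs of each color. Since $Y$ is balanced, these characters add up to zero. So
$$\Big(\bigotimes H_c\Big)^\Omega=\Big(\bigotimes H_c\Big)^{J},\quad\text{where } J=\Omega\times\mathbb G_m^d.$$
All irreducible $J$-modules occurring in the $H_c$ belong to a finite set determined by $m'$. By Hilbert's finiteness theorem and Weyl's polarization theorem, the polynomial invariants of arbitrary direct sums of modules from a fixed finite set are generated in bounded degree. Thus $\mathrm{Sym}(\bigoplus H_c)^J$ is generated in degrees at most $b$, where $b$ depends on $J$ and $m'$ only. Taking the multilinear part, we see that $(\bigotimes H_c)^J$ is spanned by tensor products of $J$-invariants of groups of at most $b$ coupons.

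Given such a product, isotope the graph so that the coupons of each group lie side by side in a ball of their own. Each ball then contains an element of $\Hom_U(\one,Y')^\Omega$, for a balanced word $Y'$ of length at most $bm'$. There are finitely many such words. By specialization, the conclusion of Proposition \ref{generic} holds for all of them, for almost all $q$. Replacing the contents of the balls by tangles, we obtain that conclusion for $Y$.

For almost all $q$, the conclusion of Proposition \ref{reconnect} holds for $V_1,\dots,V_d$ as well. If $Y$ involves all colors, we can therefore merge every closed component with an arc. Since transpositions generate the symmetric group, we can then reconnect the arcs to realize any matching. That proves (\ref{e_match}). \qed

\medskip
We prove Propositions \ref{reconnect} and \ref{bounded} now, and Proposition \ref{generic} in the next section.

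Let $q$ not be a root of unity. Recall that the full twist acts on $V(\mu)$ by $q^{(\mu,\mu+2\delta)}$. Denote by $t_\mu$ the evaluation $e^\nu\mapsto q^{2(\nu,\mu+\delta)}$. A suitably oriented meridian colored by $V(\eta)$ acts on $V(\mu)$ by $\chi_\eta(t_\mu)$. Summing the Weyl character formula over the stabilizer of a dominant weight $\lambda$ first, we get
\begin{equation}\label{e_weyl}
\chi_{k\lambda}=\sum_{\nu\in W\lambda}\frac{e^{k\nu}}{B_\nu},\qquad B_\nu=\prod_{\alpha\in\Phi,\ (\alpha,\nu)>0}(1-e^{-\alpha}),
\end{equation}
for all $k\geq0$. Note that $B_\nu(t_\mu)\neq0$ for $\mu\in\Lambda^+$.

\medskip
\noindent{\it Proof of Proposition \ref{reconnect}:} Let $V=V(\lambda)$. For $k\geq0$, let $P$ be the endomorphism of $V(k\lambda)\ot V\ot V$ which projects the first two factors onto $V((k+1)\lambda)$. Let $P'$ be its conjugate by the braiding of the last two factors. Define $f_k\in\End_U(V\ot V)$ by closing the first strand of $P'P$. Then $f_0$ is the identity. We show that $f_0$ lies in the span of the $f_k$ with $k\geq1$, and that these have the required form.

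The double braiding $C$ of $V(k\lambda)\ot V$ is diagonalizable, with eigenvalues among
$$c_\beta=q^{2k(\lambda,\beta)+(\beta,\beta+2\delta)-(\lambda,\lambda+2\delta)},$$
where $\beta$ runs over the weights of $V$. If $\beta\neq\lambda$, then the exponent of $c_\beta$ is smaller than that of $c_\lambda$ for every $k\geq0$. Hence
$$P=\prod_{\beta\neq\lambda}\frac{C-c_\beta}{c_\lambda-c_\beta}.$$
Consequently, $f_k$ is a combination of partial closures of finitely many pure braids, which do not depend on $k$. The coefficients are rational functions of $q^k$, without poles at any $k\geq0$.

In each of these tangles the closed strand is a $0$-framed unknot. After an isotopy, it is a meridian of a bundle of other strands. It acts on the $V(\mu)$-isotypic part of that bundle by $\chi_{k\lambda}(t_\mu)$, which is a Laurent polynomial in $q^k$ by (\ref{e_weyl}). Therefore, $f_k=f(q^k)$ for all $k\geq0$, where $f$ is a rational function with values in $\End_U(V\ot V)$. A linear functional vanishing on all $f_k$, $k\geq1$, vanishes on $f$ identically and, hence, on $f_0$. That proves the first claim.

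Let $k\geq1$, and let $\Pi$ be the projection of $V^{\ot(k+1)}$ onto its unique summand $V((k+1)\lambda)$. All other summands have smaller values of $(\mu,\mu+2\delta)$, so $\Pi$ is a polynomial in the full twist. Every braid acts on the image of $\Pi$ by a nonzero scalar. Hence, for \emph{every} permutation $\pi$, the projection $\Pi$ is a linear combination of framed braids with the underlying permutation $\pi$.

Embed $V(k\lambda)$ in $V^{\ot k}$. Then $f_k$ becomes a diagram with $k$ parallel closed strands, in positions $1,\dots,k$, passing through two boxes $\Pi$. Position $k+1$ is occupied by the first open strand in the first box and by the second open strand in the second box. Use the cycle $1\to2\to\dots\to k+1\to1$ in the first box and the transposition $(k,k+1)$ in the second one. Then the first strand runs through the positions $1,\dots,k$ and leaves from the second box. The second strand moves to position $k$ and leaves from the first box. No closed components remain. \qed

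\medskip
\noindent{\it Proof of Proposition \ref{bounded}:} Denote the highest weight of $T_x$ by $|x|$, and the product of the highest weight vectors by $v_x$. The module $T_x$ is tilting. It contains $V(|x|)$ with a $V$-filtered quotient, and it has a surjection $p:T_x\to\nabla(|x|)$ with a $\nabla$-filtered kernel. By (T1) and (T2), every singular vector of weight $|x|$ in a tilting module is the image of $v_x$ under a morphism from $T_x$.

In particular, if $|x|=|y|$ then some morphism $T_x\to T_y$ sends $v_x$ to $v_y$. The monoid $\Lambda^+$ is finitely presented. Let $m$ exceed the lengths of its defining relations, including the commutation relations. Then such a morphism can be found in $\mathcal S_m$. Therefore, we can write $T_\mu$ and $v_\mu$ for $T_x$ and $v_x$, with any $x$ of weight $\mu$.

We claim that, for $m$ large enough, every singular vector $u\in T_x[\lambda]$ is the image of $v_\lambda$ under a morphism $T_\lambda\to T_x$ in $\mathcal S_m$. The proposition is the case $\lambda=0$.

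{\it Step 1.} Let $V=V(\omega_j)$. We show that every singular vector $u$ of weight $\lambda$ in $\nabla(\mu)\ot V$ equals $(p\ot1)h(v_\lambda)$, for some $h:T_\lambda\to T_\mu\ot V$ in $\mathcal S_m$.

Singular vectors of $\nabla(\mu)\ot V$ correspond to $U^+$-homomorphisms $\nabla(\mu)^*\to V$. By (T1), taking the coefficient of the highest weight vector of $\nabla(\mu)$ identifies those of weight $\lambda$ with
\begin{equation}\label{e_prv}
\{y\in V[\lambda-\mu]:\ E_i^{(n)}y=0\text{ for all } i \text{ and all }n>\langle\mu,\alpha_i^\vee\rangle\}.
\end{equation}
Let $y$ correspond to $u$. Choose $c$ such that $|\langle\beta,\alpha_i^\vee\rangle|\leq c$ for all weights $\beta$ of all $V(\omega_j)$. Then $E_i^{(n)}V=0$ for $n>c$. Write $\mu$ as a sum of generators and select at most $c$ of them for each $i$. In this way we get $\mu=\nu+\mu_0$, where $\nu\in\Lambda^+$, the weight $\mu_0$ is a sum of at most $rc$ generators, and for every $i$
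$$\langle\mu_0,\alpha_i^\vee\rangle=\langle\mu,\alpha_i^\vee\rangle\quad\text{or}\quad\langle\mu_0,\alpha_i^\vee\rangle\geq c.$$
Then $\lambda_0=\lambda-\nu$ is dominant, and the space (\ref{e_prv}) is the same for $(\lambda_0,\mu_0)$ as for $(\lambda,\mu)$. So $y$ defines a singular vector of $\nabla(\mu_0)\ot V$. By (T2), it lifts to a singular vector of $T_{\mu_0}\ot V$. That lift is $h_0(v_{\lambda_0})$ for some $h_0:T_{\lambda_0}\to T_{\mu_0}\ot V$.

The pair $(\lambda_0,\mu_0)$ lies in a finite set independent of $q$. Enlarging $m$, we can therefore assume that all such $h_0$ are in $\mathcal S_m$. Put $h=1_{T_\nu}\ot h_0$. The singular vector $(p\ot1)h(v_\lambda)$ has the leading coefficient $y$, so it equals $u$.

{\it Step 2.} We prove the claim by induction on the length of $x$, the empty sequence being trivial. Let $T_x=T_{x'}\ot V$. List the dominant weights $\leq|x'|$ as $\mu_1,\mu_2,\dots$, with smaller weights first. Let $Z_a$ be the largest submodule of $T_{x'}$ whose dominant weights are among $\mu_1,\dots,\mu_a$. Then $Z_a[\mu_a]$ consists of singular vectors and, since $T_{x'}$ has a $\nabla$-filtration,
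$$Z_a/Z_{a-1}\cong\nabla(\mu_a)\ot Z_a[\mu_a].$$
Suppose that $u\in Z_a\ot V$, and put $\mu=\mu_a$. Choose a basis $\{z_l\}$ of $Z_a[\mu]$. The image of $u$ in $(Z_a/Z_{a-1})\ot V$ is a tuple of singular vectors $u_l\in\nabla(\mu)\ot V$. Let $h_l$ be the morphisms provided for them by Step 1.

By the inductive assumption, there are $g_l:T_\mu\to T_{x'}$ in $\mathcal S_m$ with $g_l(v_\mu)=z_l$. All weights of $T_\mu$ are $\leq\mu$, so $g_l$ maps into $Z_a$. A morphism to $\nabla(\mu)$ is determined by its restriction to the weight $\mu$. Hence, modulo $Z_{a-1}$, the map $g_l$ is $p$ followed by the inclusion of the $l$-th copy of $\nabla(\mu)$. It follows that
$$u-\sum_l(g_l\ot1)h_l(v_\lambda)$$
is a singular vector in $Z_{a-1}\ot V$. Induction on $a$ completes the proof. \qed

\section{Proof of Proposition \ref{generic}}

In this section $q$ is not a root of unity. We first allow closed components of other colors, and then recolor them.

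\begin{lemma}\label{anycolor}
Let $Y=Y_1\ot Y_1^*\ot\dots\ot Y_n\ot Y_n^*$, with all $Y_a$ simple. Then $\Hom_U(\one,Y)$ is spanned by tangles whose closed components are colored by modules $V(\eta)$ with $\eta\in Q$.
\end{lemma}

For $\mu\in\Lambda^+$ put $\psi_\mu=\sum_{\sigma\in\Omega}\chi_{\sigma\mu}$. By linearity, a closed component can be colored by any element of $\K[\Lambda]^W$.

\begin{lemma}\label{recolor}
For every $\mu\in\Lambda^+$, the core of the solid torus colored by $\psi_\mu$ is equal, in the skein module, to a linear combination of links colored by $V_1,\dots,V_d$.
\end{lemma}

These lemmas imply Proposition \ref{generic} as follows. Let $f\in\Hom_U(\one,Y)^\Omega$. Reorder $Y$ by a braid and write $f$ as in Lemma \ref{anycolor}. Choose a regular dominant $\eta\in Q$ fixed by no nontrivial diagram automorphism. Lemma \ref{recolor}, applied to the adjoint group and the single weight $\eta$, allows us to color all closed components by $V(\eta)$. By Proposition \ref{reconnect}, we can assume that each tangle has at most one closed component. Now average over $\Omega$. That preserves $f$ and changes the color of the closed component to $\psi_\eta/|\Omega|$. A second application of Lemma \ref{recolor} completes the argument.

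The proof of Lemma \ref{anycolor} rests on the fact that, next to a strand of very large color, isotypic projections become weight projections. This is a form of the asymptotic triviality of the fusion operator of \cite{EV}. We include a proof.

Lemma \ref{anycolor} concerns ranks of matrices over the subfield $\Q(q)\subset\K$, so we assume for its proof that $\K=\Q(q)$. This field has an absolute value with $|q|<1$. That is clear for transcendental $q$. For algebraic $q$ it follows from Kronecker's theorem and the product formula. All limits are taken with respect to this absolute value, and $\mu\to\infty$ means that $(\mu,\alpha_i)\to\infty$ for all $i$.

For a module $Z$, let $\varepsilon:V(\mu)\ot Z\to Z$ be the coefficient of the highest weight vector $v_\mu$. It is injective on singular vectors, since $V(\mu)$ is simple. For $\mu$ large, a dimension count by the Weyl character formula shows that it maps the singular vectors of weight $\mu+\beta$ onto $Z[\beta]$. In particular, it identifies
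\begin{equation}\label{e_ident}
\Hom_U(V(\mu),V(\mu)\ot Z)\cong Z[0].
\end{equation}
Under (\ref{e_ident}), composition with $1\ot f$ corresponds to $f$, for every morphism $f$.

\begin{lemma}\label{limit}
Let $Z=Z'\ot Z''$, and let $\Pi_\beta$ be the projection of $V(\mu)\ot Z'$ onto its $V(\mu+\beta)$-isotypic part. As $\mu\to\infty$, the operator on $Z[0]$ corresponding to $\Pi_\beta\ot1$ tends to the weight projection onto $Z'[\beta]\ot Z''[-\beta]$.
\end{lemma}

\begin{proof}
Fix a weight vector $x''\in Z''$. For large $\kappa$, let $u\in V(\kappa)\ot Z''$ be the singular vector with $\varepsilon(u)=x''$. Write $u=\sum u_\eta$ with $u_\eta\in V(\kappa)[\kappa-\eta]\ot Z''$. Here $\eta$ runs over a finite set independent of $\kappa$, and we can identify $V(\kappa)[\kappa-\eta]$ with $U^-_{-\eta}$. We claim that $u_\eta\to0$ for $\eta\neq0$, as $\kappa\to\infty$.

Put $z_i=q^{(\kappa,\alpha_i)}$, so that $z_i\to0$. For $y\in U^-_{-\eta}$,
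$$E_iyv_\kappa=\big(z_ia_i(y)+z_i^{-1}b_i(y)\big)v_\kappa,$$
where the linear maps $a_i,b_i$ are independent of $\kappa$. Up to nonzero scalars they are the skew derivations of $U^-$, \cite[6.14--6.17]{Ja}. For $\eta\neq0$ the map $\bigoplus_ib_i$ is injective, since the pairing between $U^-$ and $U^+$ is nondegenerate, \cite[8.30]{Ja}. The equation $E_iu=0$ reads
$$\big((b_i+z_i^2a_i)\ot1\big)u_\eta=-z_i^2\,q^{(\alpha_i-\eta,\alpha_i)}(1\ot E_i)u_{\eta-\alpha_i}.$$
The claim follows by induction on the height of $\eta$.

Now let $x'\in Z'[\gamma]$, $x''\in Z''[-\gamma]$ and $\kappa=\mu+\gamma$. Let $g:V(\kappa)\to V(\mu)\ot Z'$ be the morphism with $\varepsilon(g(v_\kappa))=x'$. The vector $(g\ot1)u$ is singular of weight $\mu$. The operator $\Pi_\beta\ot1$ fixes it if $\gamma=\beta$ and kills it otherwise. By the formula for the coproduct, $\varepsilon$ commutes with the $F_i$, so $\varepsilon(g(yv_\kappa))=yx'$ for $y\in U^-$. By the claim,
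$$\varepsilon((g\ot1)u)\to x'\ot x''.$$
Thus our operator has a basis of eigenvectors which converges to a basis of eigenvectors of the weight projection, with the same eigenvalues.
\end{proof}

\noindent{\it Proof of Lemma \ref{anycolor}:} A \emph{cut} of a tensor product of simple modules is the projection onto the subspace in which the first $j$ factors have total weight $\beta$, for some $j$ and $\beta$. Call a vector \emph{constructible} if, up to a scalar, it is obtained from $1\in\one$ by a sequence of cups, caps, crossings and cuts, using the colors $Y_a$ and $V(2\delta)$ only, with all closed components colored by $V(2\delta)$. We show first that constructible vectors span $Y[0]$.

The following operations are available on a tensor product of weight vectors.
\begin{enumerate}
\item[(a)] If $v$ spans a weight space of a module, then a cup followed by a cut inserts $v\ot v^*$, where $v^*$ is the dual weight vector.
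\item[(b)] One of the two crossings sends $x\ot y$ to a nonzero multiple of $\sum_\eta\Theta_\eta(y\ot x)$. Here $\Theta_\eta\in U^-_{-\eta}\ot U^+_\eta$, $\Theta_0=1\ot1$, and $\Theta_{\alpha_i}$ is a nonzero multiple of $F_i\ot E_i$, \cite[Ch. 7]{Ja}. A cut selects a single $\eta$. Hence we can permute the factors, and we can apply $F_i$ to any factor simultaneously with $E_i$ to any other factor.
\item[(c)] A cap removes a pair $v^*\ot v$.
\end{enumerate}

Let $y_a$ be the highest weight vector of $Y_a$. The space $Y[0]$ is spanned by vectors obtained from $\bigotimes(y_a\ot y_a^*)$ by applying monomials in the $F_i$ to the $y_a$ and monomials in the $E_i$ to the $y_a^*$. Since the total weight is zero, $F_i$ and $E_i$ are used the same number of times, say $n_i$.

Let $v$ be the highest weight vector of $V(2\delta)$. By (a), create all $y_a\ot y_a^*$, and $n_i$ auxiliary pairs $F_iv\ot(F_iv)^*$ for each $i$. Apply each required $F_i$ together with $E_i$ acting on an unused factor $F_iv$. Apply each required $E_i$ together with $F_i$ acting on an unused factor $(F_iv)^*$. At the end, every auxiliary pair is a nonzero multiple of $v\ot v^*$, and we remove it by (b) and (c). So the given vector is constructible.

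Choose finitely many constructions whose results span $Y[0]$. Run each of them with an extra strand, colored by $V(\mu)$, on the left, replacing every cut by the corresponding $\Pi_\beta\ot1$. By Lemma \ref{limit}, the resulting elements of (\ref{e_ident}) converge to a spanning set of $Y[0]$. Hence, for large $\mu$, they span $\Hom_U(V(\mu),V(\mu)\ot Y)$.

Take $\mu=k\eta$, where $\eta\in Q$ is regular dominant and $(\eta,\cdot)$ separates the finitely many weights of the modules $Z'$ occurring in the cuts. For large $k$, the numbers $(\mu+\beta,\mu+\beta+2\delta)$ are distinct for distinct weights $\beta$ of $Z'$. So each $\Pi_\beta$ is a polynomial in the full twist of $V(\mu)\ot Z'$. Therefore, $\Hom_U(V(\mu),V(\mu)\ot Y)$ is spanned by tangles.

Closing the extra strand maps this space onto $\Hom_U(\one,Y)$, since it sends $1\ot f$ to a nonzero multiple of $f$. \qed

\medskip
\noindent{\it Proof of Lemma \ref{recolor}:} Let $R$ be the set of $\Omega$-invariant $f\in\K[\Lambda]^W$ such that the core colored by $f$ is a combination of links colored by the $V_i$. It is a subalgebra. It contains all $\chi_{k\lambda_i}$, because the projection of $V_i^{\ot k}$ onto $V(k\lambda_i)$ is a polynomial in the full twist.

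For $f\in R$, encircling a link by a meridian colored by $f$ shows that the operator $\chi_\mu\mapsto f(t_\mu)\chi_\mu$ preserves $R$. Write $\mu\sim\mu'$ if $f(t_\mu)=f(t_{\mu'})$ for all $f\in R$. The equivalence classes are unions of $\Omega$-orbits. By Lagrange interpolation, the part of an element $\sum c_\mu\chi_\mu$ of $R$ supported on a single class belongs to $R$.

Every $\chi_\mu$ occurs in some monomial in the $\chi_{\lambda_i}$, and that monomial is $\Omega$-invariant. Hence,
\begin{equation}\label{e_class}
\psi_\mu\in R\quad\text{whenever the class of $\mu$ is $\Omega\mu$.}
\end{equation}
We verify this condition first for generic $\mu$ and then for all $\mu$.

Extend $n\mapsto q^n$ to a homomorphism $\Q\to\overline\K^*$, which is necessarily injective. Then $t_\mu$ is defined on the group algebra $\overline\K[\Lambda_\Q]$ of $\Lambda_\Q=\Lambda\ot\Q$, which is a domain. By the linear independence of characters of the monoid $\Lambda^+$, no nonzero element of it vanishes at all $t_\mu$. We say that a property holds for generic $\mu$ if it holds whenever $F(t_\mu)\neq0$, for some nonzero $F\in\overline\K[\Lambda_\Q]$. Finitely many such properties can be imposed at once. For example, $(\gamma,\mu+\delta)\neq0$ holds for generic $\mu$, for any given $\gamma\neq0$.

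Let $\mu$ be generic, let $\mu'\sim\mu$, and put $x=\mu+\delta$, $x'=\mu'+\delta$. The set $O=\bigcup W\lambda_i$ spans $\Lambda_\Q$, and we can assume that the numbers $(\nu,x)$, $\nu\in O$, are distinct. By (\ref{e_weyl}), the sequence $k\mapsto\chi_{k\lambda_i}(t_\mu)$ is a sum of exactly $|W\lambda_i|$ nonzero geometric progressions with distinct ratios. It coincides with the sequence for $\mu'$. So there is a permutation $s$ of $O$, preserving each $W\lambda_i$, such that
$$(\nu,x')=(s\nu,x)\quad\text{and}\quad B_\nu(t_{\mu'})=B_{s\nu}(t_\mu)\quad\text{for all }\nu\in O.$$
There are finitely many possible $s$. For each one which is not the restriction of a linear map, choose a relation $\sum c_\nu\nu=0$ with $\sum c_\nu s\nu\neq0$. This $s$ can occur only if $(\sum c_\nu s\nu,x)=0$, which fails for generic $\mu$. Thus $s$ is a linear automorphism of $\Lambda_\Q$, and $(\gamma,x')=(s\gamma,x)$ for all $\gamma$.

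It follows that $s(B_\nu)-B_{s\nu}$ vanishes at $t_\mu$. By genericity again, $s(B_\nu)=B_{s\nu}$. The Newton polytope of $B_\nu$ is a Minkowski sum of pairwise non-parallel segments. Its edge vectors are, up to sign, exactly the roots $\alpha$ with $(\alpha,\nu)>0$. Every root appears in this way for some $\nu\in O$. Hence $s$ preserves $\Phi$, so $s=w\sigma$, with $w\in W$ and a diagram automorphism $\sigma$. Since $s$ preserves each $W\lambda_i$, we have $\sigma\in\Omega$. Since $s$ is orthogonal, $x=sx'$. Both $x$ and $x'$ are strictly dominant, so $w=1$ and $\mu=\sigma\mu'$.

By (\ref{e_class}), $\psi_\eta\in R$ for generic $\eta$. Now let $\mu\sim\mu'$ be arbitrary. Then the function
$$\eta\mapsto\psi_\eta(t_\mu)-\psi_\eta(t_{\mu'})=\sum_{\sigma\in\Omega}\big(\chi_\eta(t_{\sigma\mu})-\chi_\eta(t_{\sigma\mu'})\big)$$
vanishes for generic $\eta$. By the Weyl character formula, $\chi_\eta(t_\nu)$ is the value at $t_\eta$ of a nonzero element $h_\nu\in\overline\K[\Lambda_\Q]$ supported on $W(\nu+\delta)$. Since the group algebra is a domain, $\sum_\sigma(h_{\sigma\mu}-h_{\sigma\mu'})=0$. The supports of the $h_\nu$ are disjoint for distinct dominant $\nu$, so $\mu'\in\Omega\mu$. Therefore (\ref{e_class}) applies to every $\mu$. \qed

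\section{Proof of Theorem \ref{oneknot}}

Let $m=\dim E\geq1$. Choose homogeneous ribbon graphs $S_1,\dots,S_m$ whose images form a basis of $E$, and make them disjoint by an isotopy. By our assumptions, $\deg S_j=[\gamma]\ot a_j$ for some $a_j\in A$. Choose regular dominant weights $\mu_j$ of class $a_j$, such that the numbers $\langle\mu_j,\alpha_i^\vee\rangle$ are all distinct. Then $\mu=(\mu_1,\dots,\mu_m)$ is a regular weight of the group $G^m$, fixed by no nontrivial diagram automorphism.

Every module over the quantum group of $G^m$ is a direct sum of external tensor products. For such products, the spaces of morphisms and the evaluations of graphs are the tensor products of those for the factors. Therefore, there is a linear map
$$\Psi:\Sk_{G^m}(M)\to\Sk_G(M)^{\ot m}\to\textstyle\bigwedge^mE.$$
Let $S$ be the union of the $S_j$, with $S_j$ colored through the $j$-th factor of $G^m$. Then $\Psi(S)=S_1\wedge\dots\wedge S_m\neq0$ and $\deg S=[\gamma]\ot(a_1,\dots,a_m)$.

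By Theorem \ref{main} for $G^m$, the graph $S$ is a linear combination of knots in the class $\gamma$, colored by $V(\mu)$. For at least one such knot $K$,
$$0\neq\Psi(K,V(\mu))=(K,V(\mu_1))\wedge\dots\wedge(K,V(\mu_m)).$$
These $m$ colorings of $K$ form a basis of $E$. \qed

\section{Proof of Proposition \ref{classical}}

Let $Y$ be a tensor product of the representations $\phi_i$, involving each of them, and let $Y_q$ be the corresponding word. A chord operator on $Y$ is obtained by acting with a product of elements $e_a$ on each factor, pairing the indices, and summing over them. We claim that chord operators span $\End_G(Y)^\Omega$. They belong to this space, since automorphisms preserve the Killing form.

Take $\K=\C((h))$ and $q=e^h$. By the theorem of Drinfeld, in the form of \cite[Ch. XX]{Ka} and \cite{LM}, quantum invariants of tangles are evaluations of the Kontsevich integral. Thus the operators of string links on $Y_q$ are simultaneously conjugate to power series whose coefficients are combinations of chord operators. By Theorem \ref{local}, the span of the chord operators has dimension at least $\dim\End_U(Y_q)^\Omega$.

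The intertwiners of $Y_q$ defined over $\C[[h]]$ form a direct summand of the module of all matrices, and its rank is $\dim\End_G(Y)$. Hence this summand reduces modulo $h$ to $\End_G(Y)$, compatibly with $\Omega$. So $\dim\End_U(Y_q)^\Omega=\dim\End_G(Y)^\Omega$, and the claim follows.

Since $G\rtimes\Omega$ is reductive, it is enough to prove the proposition for a free group, with generators $\gamma_1,\dots,\gamma_k$. The ring $\C[G^k]$ is generated by the matrix entries of the $\phi_i\rho(\gamma_j)$. By applying the Reynolds operator, we see that $\C[X_G(\Gamma)]^\Omega$ is spanned by the functions
\begin{equation}\label{e_tr}
[\rho]\mapsto\tr\Big(f\circ\big(\phi_{i_1}\rho(g_1)\ot\dots\ot\phi_{i_n}\rho(g_n)\big)\Big),
\end{equation}
where $g_j\in\Gamma$ and $f\in\End_G(Y)^\Omega$. Adding factors with $g_j=1$, we can assume that $Y$ involves every $\phi_i$.

Write $f=f'\pi$, where $\pi$ permutes cyclically the factors of $Y$ of each color. Then $f'\in\End_G(Y)^\Omega$, so $f'$ is a combination of chord operators. If $f'$ is a chord operator, then (\ref{e_tr}) is a sum of products of $d$ traces, one for each cycle of $\pi$, and it has the form (\ref{e_chord}). \qed

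\end{document}
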